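\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\nr}[1]{\left\|#1\right\|_{(r)}}
\newcommand{\Lp}[1]{\left\|#1\right\|_{L^p}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
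\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title{Two-Sided Wasserstein Guarantees for Empirical Measures\\ in Arbitrary Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the expected $p$-Wasserstein distance between a probability measure and the empirical measure of $n$ independent samples, up to a factor depending only on $p$.
The result holds for every $p\ge1$, every $n$, and every measure with a finite $p$th moment on a Polish metric space.
The answer is deterministic: a quantization error plus a chaining functional of an explicit class of functions on the quantizer.
To our knowledge, the best earlier description in this generality was for $p=1$ and lost a polylogarithmic factor \cite{boedihardjo2025}.
The proof adapts the split into resolution and noise that He \cite{he2026} used for private synthetic measures.

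It follows that $\sqrt n$ times the error is always nondecreasing in $n$, up to a constant.
We use this to find the optimal competitive ratio of online matching with i.i.d.\ requests when a match costs the $p$th power of the distance.
It is $\Theta_p(1)$ for $p<2$, $\Theta(\log n)$ for $p=2$, and $\Theta_p(n^{p/2-1})$ for $p>2$.
\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on a metric space $(\Omega,\rho)$, and let $\mu_n$ be the empirical measure of $n$ independent samples from $\mu$.
The size of the Wasserstein distance $W_p(\mu_n,\mu)$ has been studied since the work of Dudley \cite{dudley1969}.
It is the basic error term in statistical optimal transport, and it governs the cost of matching two random point sets \cite{akt1984,talagrand2021}.
General upper bounds are available in terms of moments, covering numbers, and intrinsic dimension \cite{boissard2014,dereich2013,fournier2015,weed2019}.
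They are designed to be sharp over a class of measures, and can be far from the truth for a given one.
Matching lower bounds have required special geometry, such as the real line \cite{bobkov2019} or the unit square \cite{akt1984}.

This leaves a natural problem: \emph{describe $\E W_p(\mu_n,\mu)$, for every $\mu$ and every $n$, by a non-random quantity.}
Boedihardjo \cite{boedihardjo2025} solved it for $p=1$ up to a polylogarithmic factor in $n$, using optimal quantization errors, and obtained partial results for $p>1$.
The case $p>1$ has a feature that the case $p=1$ lacks.
The uniform measures on $[0,1]$ and on $[0,1]\cup[2,3]$ have comparable covering numbers, and comparable quantization errors for all even $n$.
Yet their sampling errors are of order $n^{-1/2}$ and $n^{-1/(2p)}$.
A formula for $p>1$ must therefore detect whether mass can be relayed through many short moves.

Our approach comes from differential privacy.
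He \cite{he2026} analyzes a synthetic measure obtained by aggregating data on an adaptive binary tree and perturbing the aggregated masses.
Its error has two parts.
The resolution part averages the scale of the cell at which each point stops, and is computed from the law of the stopping depth.
The noise part is a complexity of the test functions, and is bounded one level at a time.
We apply this scheme to sampling noise, with a tree and a stopping rule for which it loses only a constant factor.

\subsection{Main results}

Our formula has two stages.
We first replace $\mu$ by a measure $\nu$ with finite support $V$, and then measure the size of a class of functions on $V$.
For a scale $r>0$, let $\cF_r(\nu)$ consist of all $f:V\to\R$ with $\int f\,d\nu=0$ for which some $h:V\to[0,\infty)$ satisfies
\begin{equation}\label{eq:class}
    |f(x)-f(y)|\le\frac{\rho(x,y)^p}{r^{p-1}}+h(x)\quad\text{for all }x,y\in V,
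    \qquad \int h\,d\nu\le r.
\end{equation}
Its size is measured by Talagrand's functional in $L^2(\nu)$,
\[
    \gamma_2(\cF)\coloneqq\inf_{(T_k)}\ \sup_{f\in\cF}\ \sum_{k\ge0}2^{k/2}\dist_{L^2(\nu)}(f,T_k),
\]
where $T_k\subseteq\cF$, $|T_0|=1$, and $|T_k|\le2^{2^k}$.

The proof uses two tools.
The first is a norm, dual to $\cF_r(\nu)$, which takes the place of Kantorovich--Rubinstein duality when $p>1$.
The second is an adaptive aggregation rule that leaves at most one sample point at each node of a binary tree below the root.
It turns the Poisson-like fluctuations of a sample into sums of random signs, which are dominated by Gaussian sums.

\begin{theorem}[Informal]\label{thm:informal}
For every $p\ge1$, every $n\ge1$, and every $\mu$ with a finite $p$th moment,
\[
    \E W_p(\mu_n,\mu)
    \asymp\bigl(\E W_p^p(\mu_n,\mu)\bigr)^{1/p}
    \asymp\inf_{\nu,\ r>0}\left\{W_p(\mu,\nu)+r+\frac{\gamma_2(\cF_r(\nu))}{\sqrt n}\right\},
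\]
with constants depending only on $p$. In particular,
\begin{equation}\label{eq:sqrt-informal}
    \sqrt m\;\E W_p(\mu_m,\mu)\le C_p\sqrt n\;\E W_p(\mu_n,\mu)\qquad\text{for all }m\le n.
\end{equation}
Moreover, consider online matching of $n$ i.i.d.\ requests to $n$ servers at cost $\rho^p$.
Whether or not the request distribution is known, the best competitive ratio attainable over all metric spaces is of order
\[
    \begin{cases}
        1, & 1\le p<2,\\
        \log n, & p=2,\\
        n^{p/2-1}, & p>2.
    \end{cases}
\]
\end{theorem}

\paragraph{Discussion.}
\emph{Choice of $\nu$.}
There is no need to optimize the whole expression over $\nu$.
Any nearly optimal approximation of $\mu$ by $n$ equally weighted points attains the infimum up to a constant (Theorem~\ref{thm:main}).
For $p=1$ one may also set $r=0$, and the class becomes the centered $1$-Lipschitz functions.

\emph{Gaussian behavior.}
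The functional $\gamma_2$ describes Gaussian processes, and in general it does not bound empirical processes.
For indicators of single points under the uniform law on $n$ points, the largest count fluctuation is of order $\log n/\log\log n$, while its Gaussian analogue is of order $\sqrt{\log n}$.
The main step of our proof shows that such a gap never affects the Wasserstein distance.

\emph{Explicitness.}
Evaluating $\gamma_2$ in an example can be hard.
Appendix~\ref{app:convex} replaces it by the value of an explicit convex program, at the price of a factor $O(\sqrt{\log n})$ in each direction.
We do not know whether that price is necessary.

\paragraph{Comparison with existing results.}
Relative to \cite{boedihardjo2025}, Theorem~\ref{thm:informal} has no logarithmic loss and covers every $p\ge1$, although its formula is less elementary.
When $p=1$, the decomposition theorem for general empirical processes \cite{bednorz2022,talagrand2021} also gives two-sided bounds, but one of its terms is again the expected supremum of a random process.
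The split into resolution and noise, the use of the stopping-depth law, and the level-by-level noise bound are taken from \cite{he2026}.
That paper proves upper bounds for $W_1$ on a cube using a coordinate grid, and does not consider sampling error.

For online matching with $p=1$, Gupta, Guruganesh, Peng, and Wajc \cite{gupta2019} proved a version of \eqref{eq:sqrt-informal} with an extra factor $\log n$, and obtained the ratio $O((\log\log\log n)^2)$.
Harada \cite{harada2026} extended their ratio to unknown distributions, and constant ratios were then obtained in \cite{fakcharoenphol2026,fan2026,eleven2026}.
So the case $p=1$ of our matching theorem is known, and our contribution there is the range $p>1$.
Powers of the Euclidean distance are studied in \cite{chen2026,kanoria2025}, where the rates are expressed through the dimension.
We are not aware of an earlier subpolynomial ratio for general distributions at any $p>1$.

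\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and lists the standard inequalities we use.
Section~\ref{sec:complexity} relates the class $\cF_r(\nu)$ to transport.
Section~\ref{sec:warmup} proves the lower bound, which is the easier direction.
Section~\ref{sec:tree} analyzes the adaptive aggregation and completes the characterization.
Section~\ref{sec:matching} treats online matching.

\section{Preliminaries}\label{sec:prelim}

\subsection{Wasserstein distance and sampling error}

Throughout, $(\Omega,\rho)$ is a complete separable metric space, $1\le p<\infty$, and all probability measures have a finite $p$th moment.
Constants $c,C>0$ are universal, and $c_p,C_p>0$ depend only on $p$.
We write $\eta f=\int f\,d\eta$, and $\Lp Z=(\E|Z|^p)^{1/p}$ for a random variable $Z$.

The quantity $W_p^p(\alpha,\beta)$ is the minimum of $\int\rho^p\,d\pi$ over couplings $\pi$ of $\alpha$ and $\beta$.
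Its $p$th root $W_p$ is a metric, and mixing couplings shows that $W_p^p$ is jointly convex.
Set
\[
    \bar w_n(\mu)\coloneqq\E W_p(\mu_n,\mu),
    \qquad
    w_n(\mu)\coloneqq\Lp{W_p(\mu_n,\mu)}.
\]
An \emph{$n$-point measure} has the form $\frac1n\sum_{i=1}^n\delta_{x_i}$, with repetitions allowed.
The quantization error $b_n(\mu)$ is the infimum of $W_p(\mu,\nu)$ over $n$-point measures $\nu$.
Clearly $b_n\le\bar w_n\le w_n$.

Sampling $n$ pairs from an optimal coupling of $\mu$ and $\nu$ gives empirical measures with $\E W_p^p(\mu_n,\nu_n)\le W_p^p(\mu,\nu)$. Hence
\begin{equation}\label{eq:stability}
    |w_n(\mu)-w_n(\nu)|\le2W_p(\mu,\nu),
    \qquad
    |\bar w_n(\mu)-\bar w_n(\nu)|\le2W_p(\mu,\nu).
\end{equation}

The next lemma allows us to add a common background mass to a transport problem.
It is a metric analogue of a consequence of Peyre's comparison between $W_2$ and a negative Sobolev norm \cite{peyre2018}.

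\begin{lemma}[Background mass]\label{lem:background}
For probability measures $\alpha$ and $\nu$,
\[
    W_p(\alpha,\nu)\le2p\,W_p\Bigl(\frac{\nu+\alpha}2,\nu\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\alpha_k=2^{-k}\nu+(1-2^{-k})\alpha$, so that $\alpha_0=\nu$ and $W_p(\alpha_k,\alpha)\to0$.
Since $\alpha_{k+1}=2^{-k}\frac{\nu+\alpha}2+(1-2^{-k})\alpha$, convexity gives
$W_p(\alpha_k,\alpha_{k+1})\le2^{-k/p}W_p(\nu,\frac{\nu+\alpha}2)$.
Sum over $k\ge0$ and use $1-2^{-1/p}\ge1/(2p)$.
\end{proof}

\subsection{Random sums}

The letters $\eps_i$ and $g_i$ denote independent uniform signs and independent standard Gaussian variables, unless stated otherwise.

\begin{lemma}[\cite{ledoux1991}, Chapters 3, 4, and 6]\label{lem:sums}
Let $v_1,\ldots,v_k$ lie in a finite-dimensional normed space.
\begin{enumerate}
    \item[(a)] (Kahane's inequality.) There is $\kappa_p\ge1$, depending only on $p$, such that
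    $(\E\|\sum_i\eps_iv_i\|^p)^{1/p}\le\kappa_p\,\E\|\sum_i\eps_iv_i\|$.
    The same holds with $g_i$ in place of $\eps_i$.
    \item[(b)] We have $\E\|\sum_i\eps_iv_i\|\le\sqrt{\pi/2}\;\E\|\sum_ig_iv_i\|$.
    \item[(c)] Let $\xi_i$ be independent and symmetric, and let $K\ge1$. If $\Prob\{|g_i|>u\}\le K\,\Prob\{|\xi_i|>u\}$ for all $i$ and $u>0$, then
    $\E\|\sum_ig_iv_i\|\le K\,\E\|\sum_i\xi_iv_i\|$.
    \item[(d)] (Hoffmann-J{\o}rgensen's inequality.) Let $S$ be a finite sum of independent symmetric random vectors of norm at most $a$. If $\Prob\{\|S\|>u\}\le1/24$, then $\E\|S\|\le6a+6u$.
\end{enumerate}
\end{lemma}

We also use the Sudakov--Fernique inequality \cite{vershynin2018}: if two centered Gaussian processes satisfy $\E(Y_s-Y_t)^2\le\E(Z_s-Z_t)^2$ for all $s,t$, then $\E\sup_tY_t\le\E\sup_tZ_t$.

\section{Test functions and Gaussian complexity}\label{sec:complexity}

In this section $\nu$ has finite support $V$, and $\cF_r=\cF_r(\nu)$.
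This class is a compact, convex, symmetric neighborhood of zero in the space of functions with $\nu f=0$.
It therefore defines a norm on signed measures on $V$ of total mass zero:
\[
    \nr\eta\coloneqq\max_{f\in\cF_r}\eta f.
\]

\subsection{Comparison with transport}

The following proposition compares this norm with $W_p$ in both directions.
The duality for Wasserstein balls in its proof is standard in robust optimization \cite{blanchet2019}.

\begin{proposition}\label{prop:norm}
For all $r>0$ and all probability measures $\alpha,\beta$ on $V$,
\begin{align}
    \nr{\alpha-\nu}&\le r+r^{1-p}\,W_p^p(\alpha,\nu),\label{eq:norm-upper}\\
    W_p\Bigl(\frac{\nu+\alpha}2,\frac{\nu+\beta}2\Bigr)&\le2r+2\nr{\alpha-\beta}.\label{eq:norm-lower}
\end{align}
\end{proposition}

\begin{proof}
Integrating \eqref{eq:class} against an optimal coupling with $x\sim\nu$ and $y\sim\alpha$ proves \eqref{eq:norm-upper}.

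For \eqref{eq:norm-lower}, let $B$ be the set of probability measures $\sigma$ on $V$ with $W_p(\sigma,\nu)\le r$.
It is compact and convex.
We claim that
\begin{equation}\label{eq:inclusion}
    \nr\eta\le r\quad\Longrightarrow\quad\eta\in B-B.
\end{equation}
By the bipolar theorem, it suffices to show that $rf\in\cF_r$ whenever $\nu f=0$ and $\sigma f-\tau f\le1$ for all $\sigma,\tau\in B$.
For such an $f$, put $a_\pm=\max_{\sigma\in B}(\pm\sigma f)$. Then $a_\pm\ge0$ and $a_++a_-\le1$.

The number $a_\pm$ is the maximum of $\pm\int(f(y)-f(x))\,d\pi$ over measures $\pi\ge0$ on $V\times V$ with first marginal $\nu$ and $\int\rho^p\,d\pi\le r^p$.
Linear-programming duality gives numbers $\lambda_\pm\ge0$ and functions $h_\pm$ with
\[
    \pm\bigl(f(y)-f(x)\bigr)\le\lambda_\pm\rho(x,y)^p+h_\pm(x),
    \qquad
    \lambda_\pm r^p+\nu h_\pm=a_\pm.
\]
Taking $y=x$ shows that $h_\pm\ge0$.
Thus $\lambda_\pm\le r^{-p}$ and $\nu(h_++h_-)\le1$.
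So $rf$ satisfies \eqref{eq:class} with $h=r(h_++h_-)$, which proves \eqref{eq:inclusion}.

Now let $k=\lfloor\nr{\alpha-\beta}/r\rfloor+1$, and write $(\alpha-\beta)/k=\sigma-\tau$ with $\sigma,\tau\in B$.
The probability measures $\beta_l=\beta+\frac lk(\alpha-\beta)$, $0\le l\le k$, satisfy $\sigma+\beta_l=\tau+\beta_{l+1}$. Therefore
\[
    W_p\Bigl(\frac{\nu+\beta_l}2,\frac{\nu+\beta_{l+1}}2\Bigr)
    \le W_p\Bigl(\frac{\nu+\beta_l}2,\frac{\sigma+\beta_l}2\Bigr)
      +W_p\Bigl(\frac{\tau+\beta_{l+1}}2,\frac{\nu+\beta_{l+1}}2\Bigr)
    \le2r.
\]
Summing over $0\le l<k$ gives \eqref{eq:norm-lower}.
\end{proof}

\subsection{Scale dependence in Gaussian complexity}

\begin{definition}
The Gaussian complexity of $\nu$ at scale $r$, and its optimized version at sample size $m\ge1$, are
\[
    \fG(\nu,r)\coloneqq\E\max_{f\in\cF_r}\sum_{x\in V}\sqrt{\nu(x)}\,g_xf(x),
    \qquad
    \psi_\nu(m)\coloneqq\inf_{r>0}\left\{r+\frac{\fG(\nu,r)}{\sqrt m}\right\}.
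\]
\end{definition}

The increments of this Gaussian process are the $L^2(\nu)$ distances.
So the majorizing measure theorem \cite{talagrand2021} gives
\begin{equation}\label{eq:mm}
    c\,\gamma_2(\cF_r(\nu))\le\fG(\nu,r)\le C\,\gamma_2(\cF_r(\nu)).
\end{equation}
We work with $\fG$ until the final statement.
For $p=1$, the compact sets $\cF_r$ decrease to the class $\cF_0$ of centered $1$-Lipschitz functions as $r\downarrow0$, so $\psi_\nu(m)=\fG(\nu,0)/\sqrt m$.

\begin{lemma}[Regularity]\label{lem:regular}
For all $m,t\ge1$,
\begin{equation}\label{eq:regular}
    t^{-1/2}\,\psi_\nu(m)\le\psi_\nu(tm)\le t^{-1/(2p)}\,\psi_\nu(m).
\end{equation}
Moreover, if $|V|\ge2$, then $\psi_\nu>0$ and $\sup_{m\in\mathbb N}w_m(\nu)/\psi_\nu(m)<\infty$.
\end{lemma}

\begin{proof}
The first inequality is immediate from the definition.
For $s\ge1$, \eqref{eq:class} shows that $\cF_{r/s}\subseteq s^{p-1}\cF_r$.
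With $s=t^{1/(2p)}$ we get
\[
    \psi_\nu(tm)\le\frac rs+\frac{s^{p-1}\fG(\nu,r)}{\sqrt{tm}}
    =\frac1s\left(r+\frac{\fG(\nu,r)}{\sqrt m}\right),
\]
which gives the second inequality.

Let $\delta$ and $D$ be the smallest and largest distances between distinct points of $V$.
Moving only the excess mass gives
\[
    w_m(\nu)^p\le D^p\sum_{x\in V}\E|\nu_m(x)-\nu(x)|\le D^p\sqrt{|V|/m}.
\]
For a fixed $z\in V$, the functions $\pm r^{1-p}\delta^p(\mathbf 1_{\{z\}}-\nu(z))$ belong to $\cF_r$.
Hence $\fG(\nu,r)\ge a r^{1-p}$ for some $a>0$ independent of $r$.
Put $r_0=(a/\sqrt m)^{1/p}$. Then $\psi_\nu(m)\ge\inf_r\{r+r_0^pr^{1-p}\}\ge r_0$.
Both bounds have order $m^{-1/(2p)}$, so the supremum is finite.
\end{proof}

\section{Warm-up: The lower bound}\label{sec:warmup}

When every atom has mass at least $1/n$, the counts in a sample of size $n$ fluctuate at least as much as Gaussian variables.
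No geometry is needed to exploit this.

\begin{proposition}\label{prop:lower}
Every $n$-point measure $\nu=\frac1n\sum_{i=1}^n\delta_{x_i}$ satisfies $\psi_\nu(n)\le C\,\bar w_n(\nu)$.
\end{proposition}

\begin{proof}
Both sides vanish for a point mass, so assume that $\nu$ is not one.
Set $r=48\,\bar w_n(\nu)>0$ and $t=2nr$.
Let $v_i=\delta_{x_i}-\nu$, and let $S_m=v_{I_1}+\cdots+v_{I_m}$, where the $I_l$ are independent uniform indices in $\{1,\ldots,n\}$.
The summands have mean zero, and $S_n$ has the law of $n(\nu_n-\nu)$.
Markov's inequality and \eqref{eq:norm-upper} give
\begin{equation}\label{eq:quantile}
    \Prob\bigl\{\nr{S_n}>t\bigr\}\le\frac1{48}.
\end{equation}

We first bound the individual vectors.
Fix a nonzero $f\in\cF_r$, and set $Z=S_nf$ and $s^2=\sum_if(x_i)^2$.
Then $\E Z^2=s^2$ and $\E Z^4\le\sum_if(x_i)^4+3s^4\le4s^4$.
By the Paley--Zygmund inequality, $\Prob\{|Z|>s/2\}\ge9/64$.
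Comparing with \eqref{eq:quantile} gives $s\le2t$.
Since $|v_if|=|f(x_i)|\le s$, we conclude that $\nr{v_i}\le2t$ for every $i$.

Let $S_n'$ be an independent copy of $S_n$.
Lemma~\ref{lem:sums}(d) applies to $S_n-S_n'$ with $a=4t$ and $u=2t$.
By Jensen's inequality,
\[
    \E\nr{S_n}\le\E\nr{S_n-S_n'}\le36t.
\]

The sequence $\E\nr{S_m}$ is nondecreasing and subadditive, so $\E\nr{S_m}\le36t(1+m/n)$.
Take $m$ to be an independent Poisson variable with mean $n$.
The multiplicities $N_i$ of the indices are then independent Poisson variables with mean $1$.
With independent copies $N_i'$, we obtain
\[
    \E\nr{\sum_{i=1}^n(N_i-N_i')v_i}\le144t.
\]
For $u>0$ and $k=\lfloor u\rfloor+1$,
\[
    \Prob\{|N_i-N_i'|>u\}\ge\frac{e^{-2}}{k!},
    \qquad
    \Prob\{|g_i|>u\}\le e^{-(k-1)^2/2}.
\]
So Lemma~\ref{lem:sums}(c) applies with a universal $K$.
Grouping equal points $x_i$ now gives
\[
    \sqrt n\,\fG(\nu,r)=\E\nr{\sum_{i=1}^ng_iv_i}\le288Knr.
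\]
Thus $\psi_\nu(n)\le(1+288K)r$.
\end{proof}

\section{Adaptive aggregation on a binary tree}\label{sec:tree}

We turn to the upper bound.
Fix $\nu$ with finite support $V$, $|V|\ge2$, and abbreviate $w_m=w_m(\nu)$ and $\psi=\psi_\nu$.
By Lemma~\ref{lem:regular},
\[
    A\coloneqq\sup_{m\in\mathbb N}\frac{w_m}{\psi(m)}<\infty.
\]
We will bound the resolution error by $\frac12A\psi(m)$ and the noise error by $C_p\psi(m)$.
Together these force $A\le2C_p$.

\subsection{A tree with cells of equal mass}

A general metric space has no grid, so we build the tree from good samples of $\nu$ itself.
Consider the complete binary tree of depth $J\ge1$.
Let $\cD_j$ be its set of nodes at depth $j$. Such nodes have \emph{height} $J-j$.
For a leaf $\ell$, let $\ell^{(h)}$ be its ancestor at height $h$.

\begin{lemma}[Cells]\label{lem:cells}
There is a random pair $(X,\ell)$, with $X\sim\nu$ and $\ell$ a uniform leaf, that has the following property.
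If $\nu_Q$ is the law of $X$ given that $\ell$ lies in the subtree of $Q$, then
\[
    \Lp{W_p(\delta_X,\nu_{\ell^{(h)}})}\le14A\,\psi(2^J)\,2^{h/2}
    \qquad\text{for }0\le h\le J.
\]
\end{lemma}

\begin{proof}
For each $0\le j\le J$, choose a list of $2^j$ points of $V$ whose uniform measure is within $w_{2^j}$ of $\nu$.
Some realization of a sample of size $2^j$ has this property.
Double every point of the $j$th list.
By Birkhoff's theorem, some optimal coupling of the doubled list with the next list is a bijection.
We may therefore index the lists as $(y_Q)_{Q\in\cD_j}$ so that each point is coupled to its two children.
For a uniform leaf $\ell$, this gives
\[
    \Lp{\rho(y_{\ell^{(u)}},y_{\ell^{(u+1)}})}\le w_{2^{J-u}}+w_{2^{J-u-1}},
    \qquad 0\le u<J.
\]
Couple $X\sim\nu$ with $\ell$ so that $\Lp{\rho(X,y_\ell)}\le w_{2^J}$.
By Minkowski's inequality, the definition of $A$, and \eqref{eq:regular},
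\[
    \Lp{\rho(X,y_{\ell^{(h)}})}
    \le2\sum_{u=0}^hw_{2^{J-u}}
    \le2A\,\psi(2^J)\sum_{u=0}^h2^{u/2}
    \le7A\,\psi(2^J)\,2^{h/2}.
\]
Let $X'$ be a conditionally independent copy of $X$ given $\ell^{(h)}$.
The quantity in the lemma equals $\Lp{\rho(X,X')}$, which is at most twice the last bound.
\end{proof}

The measures $\nu_Q$ play the role of cells.
Their supports may overlap, but they satisfy
\begin{equation}\label{eq:cells-sum}
    \sum_{Q\in\cD_j}\nu_Q=2^j\nu.
\end{equation}
In particular, the cell at the root is $\nu$.

\subsection{Stopping heights and resolution error}

Draw independent copies $(X_i,\ell_i)$, $1\le i\le N$, of the pair in Lemma~\ref{lem:cells}.
We will replace each $X_i$ by one of the cells above $\ell_i$, chosen as follows.

\begin{algorithm}[H]
\caption{Bottom-up aggregation}\label{alg:aggregate}
\begin{algorithmic}[1]
\Require Leaves $\ell_1,\ldots,\ell_N$ of the binary tree of depth $J$
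\State Place each index $i$ at the leaf $\ell_i$.
\For{$j=J,J-1,\ldots,1$}
    \ForAll{$Q\in\cD_j$ holding at least two indices}
        \State Keep the smallest index at $Q$ and move the others to the parent of $Q$.
    \EndFor
\EndFor
\State \Return the final node $Q(i)$ of each index $i$, and its height $H_i$.
\end{algorithmic}
\end{algorithm}

At the end, every node other than the root holds at most one index.
This rule is known in probability as parking on a tree \cite{aldous2023}.
We need only the following low-density estimate, which says that few indices climb far.

\begin{lemma}[Stopping heights]\label{lem:heights}
Let $z=3\cdot2^{p/2}$, and suppose that $Nz\le2^J$.
Then $H_i$ is independent of $(X_i,\ell_i)$ for every $i$, and
\[
    \frac1N\sum_{i=1}^N\E\,2^{pH_i/2}\le z.
\]
\end{lemma}

\begin{proof}
Applying a fixed automorphism of the tree to all the $\ell_k$ preserves their joint law and leaves $H_i$ unchanged.
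The automorphisms act transitively on the leaves, so the law of $H_i$ given $\ell_i$ does not depend on $\ell_i$.
Given $\ell_i$, the height $H_i$ is a function of the other leaves, which are independent of $(X_i,\ell_i)$.
This proves the first assertion.

Put $\lambda=N2^{-J}\le1/z$.
The number $M$ of indices starting at a given leaf satisfies
\[
    \E z^M-1\le e^{\lambda z}-1\le2\lambda z.
\]
For $h<J$, let $U_h$ be the number of indices that a given node of height $h$ sends to its parent. Then
\[
    U_0=(M-1)_+,
    \qquad
    U_h=(U'_{h-1}+U''_{h-1}-1)_+,
\]
where the primes refer to the two children.
The variables $U'_{h-1}$ and $U''_{h-1}$ are nondecreasing functions of disjoint sets of leaf counts.
Multinomial counts are negatively associated \cite{joagdev1983}, meaning that any two such functions have nonpositive covariance.
Hence $\E z^{U'_{h-1}+U''_{h-1}}\le(\E z^{U_{h-1}})^2$.

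Set $a_h=\E z^{U_h}-1$.
Every integer $y\ge0$ satisfies $z^{(y-1)_+}-1\le(z^y-1)/z$, so
\[
    a_0\le2\lambda\le1,
    \qquad
    a_h\le\frac{2a_{h-1}+a_{h-1}^2}z.
\]
By induction, $a_h\le2\lambda(3/z)^h\le1$.
Therefore $\E U_h\le a_h/(z-1)\le\lambda2^{-ph/2}$.
There are $2^{J-h}$ nodes of height $h$, which gives
\[
    \frac1N\sum_{i=1}^N\Prob\{H_i>h\}=\frac{2^{J-h}\,\E U_h}N\le2^{-h}\,2^{-ph/2}.
\]
Summing over the heights,
\[
    \frac1N\sum_{i=1}^N\E\,2^{pH_i/2}
    \le1+\sum_{h\ge0}2^{p(h+1)/2}\,2^{-h}\,2^{-ph/2}
    =1+2\cdot2^{p/2}\le z.\qedhere
\]
\end{proof}

\begin{proposition}[Resolution error]\label{prop:resolution}
Under the assumption of Lemma~\ref{lem:heights},
\[
    \left(\frac1N\sum_{i=1}^N\E W_p^p(\delta_{X_i},\nu_{Q(i)})\right)^{1/p}\le70A\,\psi(2^J).
\]
\end{proposition}

\begin{proof}
We have $Q(i)=\ell_i^{(H_i)}$.
By independence, we may condition on $H_i$ and apply Lemma~\ref{lem:cells}. This gives
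\[
    \E W_p^p(\delta_{X_i},\nu_{Q(i)})\le\bigl(14A\,\psi(2^J)\bigr)^p\,\E\,2^{pH_i/2}.
\]
Average over $i$ and use $z^{1/p}\le3\sqrt2<5$.
\end{proof}

\subsection{Noise error}

After aggregation and symmetrization, each occupied node below the root will carry a single random sign.
The next bound does not depend on which nodes are occupied.

\begin{proposition}[Noise error]\label{prop:noise}
For every set $\mathcal S$ of non-root nodes and every $r>0$,
\[
    \left(\E\nr{\sum_{Q\in\mathcal S}\eps_Q(\nu_Q-\nu)}^p\right)^{1/p}
    \le5\kappa_p\,2^{J/2}\,\fG(\nu,r).
\]
\end{proposition}

\begin{proof}
Fix a depth $j$.
Adding independent mean-zero terms cannot decrease an expected norm.
So Lemma~\ref{lem:sums}(b) gives
\[
    \E\nr{\sum_{Q\in\mathcal S\cap\cD_j}\eps_Q(\nu_Q-\nu)}
    \le\sqrt{\frac\pi2}\;\E\max_{f\in\cF_r}\sum_{Q\in\cD_j}g_Q\,\nu_Qf.
\]
By Jensen's inequality and \eqref{eq:cells-sum}, the increments of the last process satisfy
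\[
    \sum_{Q\in\cD_j}\bigl(\nu_Q(f-f')\bigr)^2\le2^j\,\|f-f'\|_{L^2(\nu)}^2.
\]
The Sudakov--Fernique inequality bounds its expected maximum by $2^{j/2}\fG(\nu,r)$.
Since $\sqrt{\pi/2}\sum_{j=1}^J2^{j/2}\le5\cdot2^{J/2}$, summing over $j$ and applying Lemma~\ref{lem:sums}(a) finishes the proof.
\end{proof}

\subsection{Accuracy of the empirical measure}

We now choose the tree to have a large constant number of leaves per sample point.
This makes the resolution error small and costs only a constant factor in the noise error.

\begin{theorem}[Gaussian upper bound]\label{thm:upper}
Every finitely supported probability measure $\nu$ satisfies $w_m(\nu)\le C_p\,\psi_\nu(m)$ for all $m\in\mathbb N$.
\end{theorem}

\begin{proof}
The case of a point mass is trivial, so we keep the notation above.
Fix $m$, put $L=(560p)^{2p}$, and choose $J$ with $Lm\le2^J<2Lm$.
Run Algorithm~\ref{alg:aggregate} with $N=2m$.
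The assumption of Lemma~\ref{lem:heights} holds because $L\ge6\cdot2^{p/2}$.

Draw signs $\eps_1,\ldots,\eps_m$ independently of everything else, and set $\eps_{m+i}=-\eps_i$. Define
\[
    \alpha_\pm=\frac1m\sum_{i:\,\eps_i=\pm1}\delta_{X_i},
    \qquad
    \beta_\pm=\frac1m\sum_{i:\,\eps_i=\pm1}\nu_{Q(i)}.
\]
Then $\alpha_+$ and $\alpha_-$ are independent empirical measures of $m$ samples from $\nu$.
In particular, $\E[\alpha_-\mid\alpha_+]=\nu$.
Lemma~\ref{lem:background} and Jensen's inequality give
\[
    w_m\le2p\Lp{W_p\Bigl(\frac{\nu+\alpha_+}2,\nu\Bigr)}
    \le2p\Lp{W_p\Bigl(\frac{\nu+\alpha_+}2,\frac{\nu+\alpha_-}2\Bigr)}.
\]
For any $r>0$, the triangle inequality, convexity, and \eqref{eq:norm-lower} yield
\[
    W_p\Bigl(\frac{\nu+\alpha_+}2,\frac{\nu+\alpha_-}2\Bigr)
    \le W_p(\alpha_+,\beta_+)+W_p(\alpha_-,\beta_-)+2r+2\nr{\beta_+-\beta_-}.
\]

The first two terms form the resolution error.
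Each index receives a given sign with probability $1/2$, independently of the aggregation.
By convexity, Proposition~\ref{prop:resolution}, and \eqref{eq:regular},
\[
    \Lp{W_p(\alpha_\pm,\beta_\pm)}\le70A\,\psi(2^J)\le\frac{70A}{560p}\,\psi(m)=\frac{A\,\psi(m)}{8p}.
\]

For the noise error, write
\[
    \beta_+-\beta_-
    =\frac1m\sum_{i=1}^m\eps_i(\nu_{Q(i)}-\nu)-\frac1m\sum_{i=1}^m\eps_i(\nu_{Q(m+i)}-\nu).
\]
Indices at the root contribute zero, and all other indices occupy distinct nodes.
Conditionally on the leaves, Proposition~\ref{prop:noise} therefore applies to each of the two sums. It gives
\[
    \left(\E\nr{\beta_+-\beta_-}^p\right)^{1/p}
    \le\frac{10\kappa_p\,2^{J/2}}m\,\fG(\nu,r)
    \le10\kappa_p\sqrt{2L}\;\frac{\fG(\nu,r)}{\sqrt m}.
\]

Combining these bounds and taking the infimum over $r$, we obtain
\[
    w_m\le\left(\frac A2+40p\kappa_p\sqrt{2L}\right)\psi(m).
\]
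This holds for every $m$, so $A\le A/2+40p\kappa_p\sqrt{2L}$.
Since $A$ is finite, $A\le80p\kappa_p\sqrt{2L}$.
\end{proof}

\begin{theorem}[Two-sided characterization]\label{thm:main}
For a finitely supported probability measure $\nu$, define
\[
    \Psi_n(\mu,\nu)\coloneqq W_p(\mu,\nu)+\inf_{r>0}\left\{r+\frac{\gamma_2(\cF_r(\nu))}{\sqrt n}\right\},
\]
and let $\Psi_n(\mu)\coloneqq\inf_\nu\Psi_n(\mu,\nu)$. Then, for every $\mu$ and $n$,
\[
    c\,\Psi_n(\mu)\le\E W_p(\mu_n,\mu)\le\bigl(\E W_p^p(\mu_n,\mu)\bigr)^{1/p}\le C_p\,\Psi_n(\mu).
\]
The same bounds hold with $\Psi_n(\mu,\nu)$ in place of $\Psi_n(\mu)$, for any $n$-point measure $\nu$ with $W_p(\mu,\nu)\le2b_n(\mu)$.
\end{theorem}

\begin{proof}
For every finitely supported $\nu$, we combine \eqref{eq:stability}, Theorem~\ref{thm:upper}, and \eqref{eq:mm}:
\[
    w_n(\mu)\le2W_p(\mu,\nu)+C_p\,\psi_\nu(n)\le C_p'\,\Psi_n(\mu,\nu).
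\]

Conversely, let $\nu$ be an $n$-point measure with $W_p(\mu,\nu)\le2\bar w_n(\mu)$.
Some realization of $\mu_n$ qualifies, and so does every $\nu$ in the last sentence of the theorem.
By \eqref{eq:stability}, $\bar w_n(\nu)\le5\bar w_n(\mu)$.
Proposition~\ref{prop:lower} and \eqref{eq:mm} then give $\Psi_n(\mu)\le\Psi_n(\mu,\nu)\le C\,\bar w_n(\mu)$.
\end{proof}

The sample size enters $\Psi_n(\mu)$ only through the factor $n^{-1/2}$.
Hence $\Psi_m(\mu)\le\sqrt{n/m}\;\Psi_n(\mu)$ for $m\le n$, and Theorem~\ref{thm:main} has the following consequence.

\begin{corollary}[Square-root law]\label{cor:sqrt}
For every $\mu$ and all $1\le m\le n$,
\[
    w_m(\mu)\le C_p\sqrt{\frac nm}\;\E W_p(\mu_n,\mu).
\]
\end{corollary}

\begin{remark}
The exponent $1/2$ cannot be lowered, as the uniform measure on $[0,1]$ shows.
The corollary implies that a rate $O(n^{-1/2})$ along any subsequence holds along the whole sequence.
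It also gives the lower bound $\E W_p(\mu_n,\mu)\ge c_p\max_{m\le n}\sqrt{m/n}\;b_m(\mu)$.
\end{remark}

\section{Online matching with power costs}\label{sec:matching}

Servers $s_1,\ldots,s_n\in\Omega$ are given in advance.
Independent requests $X_1,\ldots,X_n\sim\mu$ arrive one at a time, and each must be assigned at once to an unused server.
Assigning $x$ to $s$ costs $\rho(x,s)^p$.
Let $\ALG$ be the expected total cost of an online algorithm, and let $\OPT$ be the expected cost of the best matching in hindsight.

We use the Fair-Bias rule of \cite{gupta2019}, with the observed requests standing in for the unknown $\mu$.
The algorithm and its reduction to sampling errors follow known ideas: see \cite{chen2026,gupta2019} for known distributions, \cite{harada2026} for unknown ones, and \cite{kesselheim2013} for the exchangeability argument.
The new input is Corollary~\ref{cor:sqrt}.

\begin{algorithm}[H]
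\caption{Fair-Bias with the observed requests}\label{alg:matching}
\begin{algorithmic}[1]
\Require Servers $s_1,\ldots,s_n$
\State Set $F_0\gets\{1,\ldots,n\}$.
\For{$t=1,\ldots,n$}
    \State Observe $X_t$ and set $\mu_t\gets\frac1t\sum_{i\le t}\delta_{X_i}$.
    \State Let $\pi_t$ be a coupling of $x\sim\mu_t$ and $k\sim\operatorname{Unif}(F_{t-1})$ that minimizes $\E\rho(x,s_k)^p$.
    \State Draw $k_t\sim\pi_t(\,\cdot\mid x=X_t)$, assign $X_t$ to server $k_t$, and set $F_t\gets F_{t-1}\setminus\{k_t\}$.
\EndFor
\end{algorithmic}
\end{algorithm}

Ties between couplings are broken by a fixed measurable rule that depends only on $(\mu_t,F_{t-1})$, and not on the order of arrival.

\begin{theorem}[Optimal competitive ratio]\label{thm:matching}
Let
\[
    R_p(n)\coloneqq\frac1n\sum_{m=1}^n\left(\frac nm\right)^{p/2}.
\]
For every metric space, set of servers, and request distribution, Algorithm~\ref{alg:matching} satisfies $\ALG\le C_pR_p(n)\,\OPT$.
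Conversely, for every $n$ there is an instance on $[0,1]$ with $\OPT>0$ on which every online algorithm, even one that knows $\mu$, has $\ALG\ge c_pR_p(n)\,\OPT$.
\end{theorem}

For fixed $p$, the order of $R_p(n)$ is $1$ if $p<2$, $\log n$ if $p=2$, and $n^{p/2-1}$ if $p>2$.

\begin{proof}
For nonempty $F\subseteq\{1,\ldots,n\}$, write $\sigma_F=|F|^{-1}\sum_{k\in F}\delta_{s_k}$.
We show by induction that $F_t$ is a uniform subset of size $n-t$, independent of $\mu_t$.
The set $F_0$ is deterministic.
Suppose that the statement holds at time $t-1$.
Since $X_t$ is independent of the past, $F_{t-1}$ is independent of $(\mu_t,X_t)$.
By exchangeability, the law of $X_t$ given $(\mu_t,F_{t-1})$ is $\mu_t$.
So the conditional law of $(X_t,k_t)$ is $\pi_t$, and $k_t$ is conditionally uniform on $F_{t-1}$.
This completes the induction and shows that
\[
    \ALG=\sum_{t=1}^n\E W_p^p(\mu_t,\sigma_{F_{t-1}}).
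\]

Put $\theta=(\OPT/n)^{1/p}$.
To generate a uniform set $F$ of $m$ servers, take an optimal offline matching and an independent uniform set $I$ of $m$ request indices, and let $F$ be the servers matched to $I$.
The requests indexed by $I$ are $m$ independent samples from $\mu$, and their edges have expected average cost $\theta^p$.
Hence $\Lp{W_p(\mu,\sigma_F)}\le w_m(\mu)+\theta$. It follows that
\[
    \ALG\le\sum_{t=1}^n\bigl(w_t(\mu)+w_{n-t+1}(\mu)+\theta\bigr)^p.
\]
Next, $\Lp{W_p(\mu_n,\sigma_{F_0})}=\theta$, and Jensen's inequality gives $W_p(\mu,\sigma_{F_0})\le\theta$.
Thus $w_n(\mu)\le2\theta$, and Corollary~\ref{cor:sqrt} gives $w_m(\mu)\le C_p\sqrt{n/m}\;\theta$ for all $m\le n$.
Substituting proves the upper bound.

For the lower bound, let $\mu$ be uniform on $[0,1]$ and let $s_k=k/n$.
The $k$th smallest request is within $D_n=\sup_x|\mu_n([0,x])-x|$ of $s_k$.
The Dvoretzky--Kiefer--Wolfowitz inequality $\Prob\{D_n>u\}\le2e^{-2nu^2}$ therefore gives $\OPT\le C_pn^{1-p/2}$.

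If $p<2$, the claim follows from $\ALG\ge\OPT$.
If $p>2$, observe that the last request is independent of the last free server.
Hence $\ALG\ge\min_s\E|X_n-s|^p=2^{-p}/(p+1)$, which suffices.

Finally, let $p=2$.
Put $e_t=X_t-s_{k_t}$, $Z_i=\sqrt{12}\,(X_i-\frac12)$, and $a_{ti}=\E[e_tZ_i]$.
The algorithm is online, so $a_{ti}=0$ for $t<i$.
It uses every server once, so $\sum_te_t-\sum_tX_t$ is constant.
Together these give $\sum_{t\ge i}a_{ti}=1/\sqrt{12}$.
The $Z_i$ are orthonormal, so the Bessel and Cauchy--Schwarz inequalities yield
\[
    \ALG=\sum_{t=1}^n\E e_t^2
    \ge\sum_{i=1}^n\sum_{t=i}^na_{ti}^2
    \ge\frac1{12}\sum_{i=1}^n\frac1{n-i+1}
    =\frac{R_2(n)}{12}.
\]
Since $\OPT\le C$ in this case, the proof is complete.
\end{proof}

\appendix

\section{Convex-programming form of the complexity}\label{app:convex}

Let $\nu$ be an $n$-point measure with support $V$.
Call $F:V\to\R^V$ \emph{admissible} if $\nu F=0$ and $F$ satisfies \eqref{eq:class} with the Euclidean norm in place of the absolute value. Define
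\[
    \fT(\nu,r)\coloneqq\max_{F\text{ admissible}}\ \sum_{x\in V}\sqrt{\nu(x)}\,F_x(x)
    =\max_{F\text{ admissible}}\tr\sqrt{\Cov_\nu F}.
\]
The two maxima agree because admissibility is invariant under orthogonal maps of $\R^V$, and the trace norm of a matrix $M$ is the maximum of $\tr(MO)$ over orthogonal $O$.
The first maximum is a second-order cone program in $(F,h)$ with $O(n^2)$ variables and constraints.

\begin{proposition}\label{prop:convex}
For every $r>0$,
\[
    \frac{c}{\sqrt{\log(2n)}}\,\fT(\nu,r)\le\fG(\nu,r)\le C\sqrt{\log(2n)}\;\fT(\nu,r).
\]
Consequently, if $W_p(\mu,\nu)\le2b_n(\mu)$, then $\E W_p(\mu_n,\mu)$ is within a factor $C_p\sqrt{\log(2n)}$ of
\[
    W_p(\mu,\nu)+\inf_{r>0}\left\{r+\frac{\fT(\nu,r)}{\sqrt n}\right\}.
\]
\end{proposition}

\begin{proof}
Let $g=(g_x)_{x\in V}$, and let $S(g)$ be the maximum in the definition of $\fG(\nu,r)$.

Fix a nonzero admissible $F$.
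Let $M(g)$ be the maximum of $|\langle g,F(x)-F(y)\rangle|/\|F(x)-F(y)\|_2$ over pairs with $F(x)\ne F(y)$.
There are at most $n^2$ pairs, so $\E M(g)^2\le C\log(2n)$.
The function $\langle g,F\rangle$ belongs to $M(g)\cF_r$. Hence
\[
    \sum_x\sqrt{\nu(x)}\,F_x(x)
    =\E\sum_x\sqrt{\nu(x)}\,g_x\langle g,F(x)\rangle
    \le\E[M(g)S(g)].
\]
Cauchy--Schwarz and Lemma~\ref{lem:sums}(a) prove the first inequality.

For the second, choose measurably a maximizer $f_g\in\cF_r$ for $S(g)$, and let $h_g$ be the smallest function that witnesses \eqref{eq:class} for it.
Since $\nu(x)\ge1/n$, we have $h_g\le nr$.
Define $F(x)=\E[f_g(x)\,g]$. Then $\nu F=0$ and $\sum_x\sqrt{\nu(x)}F_x(x)=\fG(\nu,r)$.
Put $u=\sqrt{2\log n}$.
For a unit vector $v$ and $\zeta=|\langle v,g\rangle|$, we have $\E\zeta\le1$ and $\E[\zeta\mathbf 1_{\{\zeta>u\}}]\le1/n$. Therefore
\[
    \langle v,F(x)-F(y)\rangle
    \le\E\bigl[\zeta\,\bigl(r^{1-p}\rho(x,y)^p+h_g(x)\bigr)\bigr]
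    \le r^{1-p}\rho(x,y)^p+u\,\E h_g(x)+r.
\]
So $F/(u+1)$ is admissible, which proves the second inequality.
The last assertion follows from Theorem~\ref{thm:main} and \eqref{eq:mm}.
\end{proof}

\end{document}
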